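# Maximal $L^q$-regularity for the inhomogeneous inverse mean curvature flow and for nonlinear gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Calderón–Zygmund estimates for $-\operatorname{div}(Du/|Du|)+|Du|=f$, whose solutions were known to be of bounded variation. Integrable data give $u\in W^{1,1}_{\rm loc}$. Data in $L^q$ give $e^{-u}\in W^{1,q}_{\rm loc}$ for every $1<q<\infty$, and $u\in W^{1,q}_{\rm loc}$ if $f\ge0$ and $q>(N-1)/2$. The same method proves maximal $L^q$-regularity, $1<q<\infty$, for every completely accretive gradient flow, including the parabolic $p$-Laplace equation and the total variation flow.

## 1. Results

### The inverse mean curvature flow

Let $U\subset\mathbb R^N$ be open, $N\ge2$, and $f\in L^1_{\rm loc}(U)$. We consider
$$-\operatorname{div}\Big(\frac{Du}{|Du|}\Big)+|Du|=f. \tag{1}$$
Following Latorre and Segura de León [LS], a *solution* is a function $u\in BV_{\rm loc}(U)$, locally bounded below and without jump part, for which there is a vector field $z$ with
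$$|z|\le1,\qquad -\operatorname{div}z+|Du|=f,\qquad (z,DT_ku)=|DT_ku|\quad(k>0).$$
Here $T_k$ is truncation at height $k$ and $(\cdot,\cdot)$ is Anzellotti's pairing [An].

For $f=0$ this is the weak flow of Huisken and Ilmanen [HI]. Chen and Lien [CL] proved that locally bounded $BV$ solutions are then locally Lipschitz.

For $f\ge0$, the Dirichlet problem in a bounded Lipschitz domain has a unique solution with zero trace, and this solution is nonnegative. This was proved for $f\in L^q$, $q>N$, in [MS], for $f\in L^{N,\infty}$ in [LS1], and for $f\in L^1$ in [LS]. The solution is bounded if $q>N$ [MS] and lies in $L^{Nq/(N-q)}$ if $1<q<N$ [LS]. To my knowledge, for such data $Du$ was known only to be a measure without jump part.

**Theorem 1.** *Let $u$ solve (1) in $U$, let $B_{2R}\Subset U$, and let $1<q<\infty$. The following hold with constants $C,\kappa>0$ depending only on $N$ and $q$.*

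*(a) $u\in W^{1,1}_{\rm loc}(U)$.*

*(b) We have*
$$\|\nabla e^{-u}\|_{L^q(B_R)}\le C\big(\|e^{-u}f\|_{L^q(B_{2R})}+R^{N/q-1}\|e^{-u}\|_{L^\infty(B_{2R})}\big).$$

*(c) Suppose that $q>N$, or that $q>(N-1)/2$ and $\|f_-\|_{L^N(B_{2R})}\le\kappa$. Then*
$$\|\nabla u\|_{L^q(B_R)}\le C\big(\|f\|_{L^q(B_{2R})}+R^{N/q-1}\big).$$

The right-hand side in (c) does not involve $u$. For $f\in L^q$ with $q>N$, it follows that solutions are Hölder continuous.

**Corollary 2.** *Let $\Omega$ be a bounded Lipschitz domain, let $0\le f\in L^1(\Omega)$, and let $u$ be the solution with zero trace. Then $u\in W^{1,1}_0(\Omega)$.*

*Suppose also that $\Omega$ is convex or $C^{1,1}$, and that $f\in L^q(\Omega)$ with $1<q<\infty$. Then $T_ku\in W_0^{1,q}(\Omega)$ for all $k$, and $u\in W^{1,q}_0(\Omega)$ if $q>(N-1)/2$. For convex $\Omega$,*
$$\|\nabla e^{-u}\|_q\le C(N,q)\|e^{-u}f\|_q,\qquad\text{and}\qquad \|\nabla u\|_q\le C(N,q)\|f\|_q\ \text{ if }q>\tfrac{N-1}2 .$$

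In dimensions two and three, therefore, $0\le f\in L^q$ implies $u\in W^{1,q}$ for every $1\le q<\infty$. This is the $1$-Laplacian counterpart of P.-L. Lions' maximal regularity problem for $-\Delta u+|\nabla u|^\gamma=f$, solved by Cirant and Goffi [CG]. For $f\ge0$ our result holds well below the scaling exponent $q=N$.

Section 6 shows that (c) fails for $q=\infty$, and for general signed data at $q=N$. We do not decide whether (c) holds for $f\ge0$ when $N\ge4$ and $1<q\le(N-1)/2$.

### Gradient flows

Let $(X,\mu)$ be $\sigma$-finite. Let $J:L^2(X)\to[0,\infty]$ be convex and lower semicontinuous, with $J(0)=0$. Assume that $A=\partial J$ is *completely accretive* [BC]:
$$\int_X(a-b)\,\theta(u-v)\,d\mu\ge0\qquad(a\in Au,\ b\in Av) \tag{2}$$
for every nondecreasing Lipschitz $\theta$ with $\theta(0)=0$. We call such $\theta$ *admissible*. Put $Q=(0,T)\times X$.

For $f\in L^2(Q)$, Brezis [Br] proved that
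$$u'+Au\ni f,\qquad u(0)=0 \tag{3}$$
has a unique solution, and that $\|u'\|_2\le\|f\|_2$. For linear $A$, Lamberton [La] extended this to all $1<q<\infty$.

For the parabolic $p$-Laplacian, the known results include the $L^2$ theory [AH, CM], Bernstein-type estimates [GL], and bounds on $u_t$ when $f=0$ [LLYZ]. For the total variation flow with rough data, see [LS2]. I know of no previous estimate of $\|u_t\|_q$ by $\|f\|_q$ for these equations when $p\ne2$ and $q\ne2$.

**Theorem 3.** *There is an absolute constant $C$ such that the solution of (3) satisfies*
$$\|u'\|_{L^q(Q)}\le \frac{Cq^2}{q-1}\|f\|_{L^q(Q)}\quad(1<q<\infty),\qquad |\{|u'|>\lambda\}|\le\frac C\lambda\|f\|_{L^1(Q)}\quad(\lambda>0).$$

Condition (2) follows from
$$J(u-\theta(u-v))+J(v+\theta(u-v))\le J(u)+J(v)\qquad(0\le\theta'\le1).$$
This inequality holds for convex integral functionals of $\nabla u$ and passes to their lower semicontinuous envelopes. So consider $u_t-\Delta_pu=f$, $u(0)=0$, with $1\le p<\infty$, on any open set, with homogeneous Dirichlet or Neumann conditions. Theorem 3 gives
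$$\|u_t\|_{L^q}+\|\Delta_pu\|_{L^q}\le C_q\|f\|_{L^q},$$
with a constant independent of $p$, $T$, the dimension and the domain. For an initial datum $u_0$ with $a_0\in Au_0$, apply the theorem to $J(u_0+\cdot)-J(u_0)-\langle a_0,\cdot\rangle$ and $f-a_0$.

### Method

Ouyang, Spector and Stockdale [OSS] used an obstacle problem as a Calderón–Zygmund decomposition. De Filippis, Kuusi and Mingione [DKM] did so for nonlinear elliptic equations. That device descends from a known estimate to smaller exponents, and we use it for this purpose.

The new step reaches arbitrarily large exponents. We regularize the solution by a *stationary* obstacle problem at height $\lambda$ and follow, along the flow, the energy that this regularization removes. Its nonnegativity gives an $L^2$ estimate for the part of the operator above height $\lambda$. Section 2 contains the simplest form of the argument. For (1), the role of time is played by $u$ itself.

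## 2. Proof of Theorem 3

**Reduction to Lipschitz $A$.** Let $A_\varepsilon=\nabla J_\varepsilon$ be the Yosida approximation. If $a=A_\varepsilon u$ and $b=A_\varepsilon v$, then $a\in A(u-\varepsilon a)$ and $b\in A(v-\varepsilon b)$. Moreover,
$$(a-b)\theta(u-v)\ge(a-b)\theta(u-v-\varepsilon(a-b)).$$
Hence $A_\varepsilon$ satisfies (2).

The corresponding solutions $u_\varepsilon$ converge to $u$ in $C([0,T];L^2)$, and $u'_\varepsilon\rightharpoonup u'$ in $L^2(Q)$ [Br]. The energy identities $\|u_\varepsilon'\|_2^2=\int_Qfu_\varepsilon'-J_\varepsilon(u_\varepsilon(T))$ and lower semicontinuity give $\limsup\|u'_\varepsilon\|_2\le\|u'\|_2$. Thus $u_\varepsilon'\to u'$ strongly, and we may assume that $A$ is Lipschitz on $L^2$. Put $a=Au=f-u'$.

**Exponents $q>2$.** Fix $\lambda,\delta>0$, and let $\Gamma$ be the maximal monotone graph $\Gamma(e)=\lambda\operatorname{sign}e+\delta e$. Define
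$$I(u)=\min_{e\in L^2}\Big\{J(u-e)+\lambda\|e\|_1+\tfrac\delta2\|e\|_2^2\Big\}.$$
The minimizer satisfies $b:=A(u-e)\in\Gamma(e)$ a.e. The function $I$ is convex and $I(u+v)\le I(u)+\langle b,v\rangle+C\|v\|_2^2$. So $I$ is $C^1$ with gradient $b$. Since $0\le I\le J$ and $u(0)=0$,
$$\int_Q(a-b)(f-a)=(J-I)(u(T))\ge0. \tag{4}$$

Next, if $s\in L^2(X)$, $s\in\Gamma(e)$ a.e., and $\theta$ is admissible, then
$$\int_X(a-b)\,\theta(s)\,d\mu\ge0. \tag{5}$$
Indeed, $s=\Gamma_\tau(e+\tau s)$, where $\Gamma_\tau$ is the Yosida approximation of $\Gamma$. Apply (2) to $u+\tau s$ and $u-e$ with the admissible function $\theta\circ\Gamma_\tau$, and let $\tau\to0$.

On $S=\{|b|+|f|\le\lambda\}$ we have $e=0$, so $s=b-f1_S\in\Gamma(e)$. Integrating (5) with $\theta=\mathrm{id}$ in time and adding (4) gives $\int_Q(a-b)^2\le\int_{Q\setminus S}(a-b)f$. Therefore
$$\int_Q(a-b)^2\le\int_{Q\setminus S}f^2.$$

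For $t>0$ put $\Phi(t)=\int_Q(|a|-t)_+^2$. Use (5) with $s=b$ and $\theta(b)=(|b|-t)_+\operatorname{sign}b$. By convexity, $\int_Q(|b|-t)_+^2\le\Phi(t)$.

Write $\lambda=t+3k$ with $t,k>0$. The set $\{|f|\le k\}\setminus S$ lies in $\{|b|>t+2k\}$, which has measure at most $\Phi(t)/(4k^2)$. Also $(|a|-\lambda)_+\le|a-b|+\delta|e|$, and $\|\delta e\|_{L^2(X)}^2\le2\delta J(u)$. Letting $\delta\to0$ yields
$$\Phi(t+3k)\le\tfrac14\Phi(t)+\int_{\{|f|>k\}}f^2. \tag{6}$$

Choose $k=\lambda/(5q)$, multiply by $\lambda^{q-3}$, and integrate over $0<\lambda<L$. All terms are finite. Since $(1-\frac3{5q})^{2-q}\le2$, the first term on the right can be absorbed. Letting $L\to\infty$,
$$\frac{\|a\|_q^q}{q(q-1)(q-2)}=\frac12\int_0^\infty\lambda^{q-3}\Phi(\lambda)\,d\lambda\le\frac{(5q)^{q-2}}{q-2}\|f\|_q^q .$$
Hence $\|a\|_q\le5q\|f\|_q$ and $\|u'\|_q\le6q\|f\|_q$.

**Exponents $q\le2$.** Fix $\lambda>0$. Put $f^g=f1_{\{|f|\le\lambda\}}$ and $f^b=f-f^g$. Solve the Lipschitz differential equation in $L^2(X)$
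$$u_\delta'+Au_\delta=f^g+\lambda s_\delta,\qquad s_\delta=T_1\big((u-u_\delta)/\delta\big),\qquad u_\delta(0)=0.$$
Subtract it from (3) and test with $s_\delta$. By (2), $\lambda\|s_\delta\|_2^2\le\|f^b\|_1$. The case $q=3$ therefore gives
$$\|u_\delta'\|_3^3\le C\int_Q\min(|f|^3,\lambda^2|f|).$$

Since $s_\delta\in\operatorname{sign}(u-u_\delta-\delta s_\delta)$, monotonicity gives
$$\tfrac12\|(u_\delta-u_{\delta'})(t)\|_2^2\le-\lambda\int_0^t\!\!\int_X(s_\delta-s_{\delta'})(\delta s_\delta-\delta's_{\delta'})=O(\delta+\delta').$$
So $u_\delta$ converges in $C([0,T];L^2)$, and weakly in $H^1(0,T;L^2)$, to a function $\bar u$ whose derivative obeys the same $L^3$ bound. Fatou's lemma gives $\lambda|\{u\ne\bar u\}|\le\|f^b\|_1$. Finally, $u'=\bar u'$ a.e. on $\{u=\bar u\}$. Thus
$$|\{|u'|>\lambda\}|\le C\int_Q\min\big(|f/\lambda|^3,|f/\lambda|\big).$$
This implies the weak-type bound. Integration against $\lambda^{q-1}d\lambda$ proves the estimate for $1<q\le2$. ∎

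## 3. The main estimate for equation (1)

Let $\mathbb T$ be a flat $N$-torus. For $\varepsilon>0$ and $y\in C^\infty(\mathbb T)$, write
$$\omega=\sqrt{\varepsilon^2+|\nabla y|^2},\qquad \tilde z=\nabla y/\omega .$$

**Proposition 4.** *For $r\ge3$, with $C_r$ depending only on $r$,*
$$\|\nabla e^y\|_r\le C_r\big(\|\operatorname{div}(e^y\tilde z)\|_r+\varepsilon\|e^y\|_r\big).$$

*Proof.* Put $v=ry$, $d\nu=e^vdx$ and $F(\xi)=\sqrt{r^2\varepsilon^2+|\xi|^2}-r\varepsilon$. Define
$$\mathcal H(v)=-e^{-v}\operatorname{div}\big(e^vF'(\nabla v)\big)+F(\nabla v),\qquad a=\mathcal H(v),\qquad \varphi=\tfrac1rF(\nabla v)-a.$$
A direct computation gives
$$\tfrac1rF(\nabla v)=\omega-\varepsilon,\qquad \varphi=e^{-y}\operatorname{div}(e^y\tilde z)+(r-1)(\varepsilon-\varepsilon^2/\omega).$$
Since $|\nabla y|\le\varepsilon+a_++|\varphi|$, it suffices to prove $\|a_+\|_{L^r(\nu)}\le C_r\|\varphi\|_{L^r(\nu)}$. We shall use that $\int e^V\mathcal H(V)=\int e^VF(\nabla V)$ for every smooth $V$.

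*Step 1: a penalized obstacle problem.* We use an exponential penalty, as Berman [Be] does for Monge–Ampère envelopes. For $\lambda>0$ and $n\ge1$, solve
$$\mathcal H(V)+\sigma=\lambda,\qquad \sigma=e^{n(V-v)}. \tag{7}$$
The linearization of $\mathcal H$ at $V$ is $L\psi=-e^{-V}\operatorname{div}(e^VF''(\nabla V)\nabla\psi)$. It is symmetric with respect to $e^Vdx$. Differentiating (7), with a dot denoting $\partial_\lambda$, gives
$$(L+n\sigma)\partial_kV=n\sigma\,\partial_kv,\qquad (L+n\sigma)\dot V=1. \tag{8}$$

The maximum principle gives
$$\min v\le V-n^{-1}\log\lambda\le\max v,\qquad \|\nabla V\|_\infty\le\|\nabla v\|_\infty.$$
So (7) is uniformly elliptic on its solutions. The continuity method, with $v$ replaced by $\tau v$ for $0\le\tau\le1$, and standard elliptic estimates [GT] give a smooth solution. It is unique by the maximum principle, and smooth in $\lambda$ by the implicit function theorem. By (8), $\dot V\ge0$. Evaluating (7) at the extrema of $V-v$ gives
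$$\lambda-\max a\le\sigma\le\lambda-\min a. \tag{9}$$

*Step 2: differentiation in the height.* By (8) and the convexity of $F$,
$$LF(\nabla V)\le F'(\nabla V)\cdot L\nabla V=n\sigma F'(\nabla V)\cdot(\nabla v-\nabla V)\le n\sigma\big(F(\nabla v)-F(\nabla V)\big).$$
By (8) and symmetry, every smooth $\psi$ satisfies
$$\int e^V\psi=\int e^V\dot V(L+n\sigma)\psi.$$

Put $S_\lambda=\frac n{n+1}\sigma^{1+1/n}$ and $M(\lambda)=\int S_\lambda\,d\nu$. Then $e^v\dot S_\lambda=n\sigma e^V\dot V\ge0$. Taking $\psi=1$ and $\psi=F(\nabla V)$, we obtain
$$M'=\int e^V=\int\sigma^{1/n}d\nu,\qquad \int\dot S_\lambda F(\nabla v)\,d\nu\ge\int e^VF(\nabla V). \tag{10}$$
The last integral equals $\int e^V(\lambda-\sigma)=\lambda M'-(1+\frac1n)M$. Hence, for $\Lambda>\lambda$,
$$\int(S_\Lambda-S_\lambda)F(\nabla v)\,d\nu\ge\Lambda M(\Lambda)-\lambda M(\lambda)-\big(2+\tfrac1n\big)\int_\lambda^\Lambda M. \tag{11}$$

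*Step 3: the limit $n\to\infty$.* By (9) and (10), the maps $\lambda\mapsto S_\lambda$ are nondecreasing, locally bounded in $L^\infty$, and locally equi-Lipschitz into $L^1$. So along one subsequence, $S_\lambda$ converges weakly-$*$ for every $\lambda$. The limit $\sigma_\lambda\ge0$ is nondecreasing in $\lambda$. Since $S_\lambda-\sigma\to0$ uniformly, also $\sigma\rightharpoonup\sigma_\lambda$.

For fixed $\lambda$, both $\nabla V$ and $\operatorname{div}F'(\nabla V)$ are bounded uniformly in $n$. The identity
$$\int\operatorname{div}F'(\nabla V)\,\Delta V=\int F_{ij}(\nabla V)V_{ik}V_{jk}$$
then bounds $V$ in $W^{2,2}$. Let $\bar V$ be a subsequential limit, uniform and weak in $W^{2,2}$. Then $\bar V\le v$ and $\sigma_\lambda=\lambda-\mathcal H(\bar V)$.

On $\{\bar V<v\}$ we have $\sigma_\lambda=0$. Almost everywhere on $\{\bar V=v\}$ the first and second derivatives of $\bar V$ and $v$ agree, so $\sigma_\lambda=\lambda-a$. Thus, with $O_\lambda=\{\sigma_\lambda=0\}$,
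$$b_\lambda:=a-\lambda+\sigma_\lambda=(a-\lambda)1_{O_\lambda},\qquad |b_\lambda|\ge(a-\lambda)_+ .$$
The sets $O_\lambda$ decrease, and by (9) they are null for large $\lambda$. So there is a bounded function $a^*\ge0$ such that, for a.e. $\lambda$, $O_\lambda=\{a^*>\lambda\}$ up to a null set.

Let $\Theta(\lambda)=\int b_\lambda\,d\nu$. By (9) and (10), $M'\le(1+o(1))\nu(\mathbb T)$. So $\Theta$ is nonincreasing, and it vanishes for large $\lambda$.

Now pass to the limit in (11) with $\Lambda$ large, and substitute $\sigma_\lambda=b_\lambda+\lambda-a$. The terms coming from $\lambda-a$ cancel, because $\int a\,d\nu=\int F(\nabla v)\,d\nu$. We conclude that
$$\Theta(\lambda)\ge0,\qquad \int b_\lambda F(\nabla v)\,d\nu\le\lambda\Theta(\lambda)+2\int_\lambda^\infty\Theta. \tag{12}$$

*Step 4: integration in $\lambda$.* All norms in this step are taken with respect to $\nu$. The first inequality in (12) gives $\lambda\nu(O_\lambda)\le\int_{O_\lambda}a_+\,d\nu$. Integrate against $\lambda^{r-2}$ and use Hölder's inequality, as in Doob's maximal inequality. This gives
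$$\|a^*\|_r\le\tfrac r{r-1}\|a_+\|_r.$$

We have $F(\nabla v)=r(a+\varphi)$ and $ab_\lambda=b_\lambda^2+\lambda b_\lambda$. So the second inequality in (12) reads
$$r\int(b_\lambda^2+\varphi b_\lambda)\,d\nu\le-(r-1)\lambda\Theta(\lambda)+2\int_\lambda^\infty\Theta .$$
Integrate against $\lambda^{r-3}d\lambda$. The right-hand side becomes
$$\Big(\frac2{r-2}-(r-1)\Big)\int_0^\infty\lambda^{r-2}\Theta(\lambda)\,d\lambda,$$
which is nonpositive since $r\ge3$. On the left, $2(b_\lambda^2+\varphi b_\lambda)\ge(a-\lambda)_+^2-\varphi^21_{O_\lambda}$. Therefore
$$\frac{2\|a_+\|_r^r}{r(r-1)(r-2)}\le\frac1{r-2}\int\varphi^2(a^*)^{r-2}d\nu\le C_r\|\varphi\|_r^2\|a_+\|_r^{r-2}.$$
This proves the proposition. ∎

We shall apply Proposition 4 to the following smooth solutions.

**Lemma 5.** *Let $g\in C^\infty(\mathbb T\times(0,\infty))$ and $0<c<1$. Suppose that $g(x,t)>0$ for $t\ge2$ and $g(x,t)<0$ for $t\le c$. Then $\operatorname{div}(e^y\tilde z)=g(x,e^y)$ has a smooth solution with $c\le e^y\le2$.*

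*Proof.* Put $P(x,y)=e^{-y}g(x,e^y)$. By the Leray–Schauder method [GT, Chapters 11 and 13], it suffices to bound in $C^1$ the solutions of
$$\operatorname{div}\tilde z+\tau\tilde z\cdot\nabla y=\tau P(x,y)+(1-\tau)y,\qquad0\le\tau\le1.$$
The maximum principle gives $c\le e^y\le2$.

At a maximum point of $|\nabla y|$ we have $D^2y\,\nabla y=0$, so $\operatorname{div}\tilde z=\Delta y/\omega$. Differentiating the equation in the direction $\tilde z$ at this point gives
$$|D^2y|^2/\omega^2+(1-\tau)|\nabla y|^2/\omega\le C\tau(1+\omega).$$
Using $|D^2y|^2\ge(\Delta y)^2/N$ and the equation, we get
$$N^{-1}(\tau\omega-C)_+^2+(1-\tau)(\omega-\varepsilon)\le C\tau(1+\omega).$$
This bounds first $\tau\omega$ and then $(1-\tau)\omega$. ∎

## 4. Proof of Theorem 1(a) and (b)

Let $u$ be a solution of (1). Put $w=e^{-u}$, $Y=-wz$ and $h=wf$.

By [LS, Proposition 3.3], $(z,DG(u))=G'(u)|Du|$ for bounded increasing Lipschitz $G$, and hence for differences of such functions. This applies locally to $G(u)=w\gamma(w)$ with $\gamma\in C^1(\mathbb R)$, and gives
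$$\operatorname{div}(\gamma(w)Y)=\gamma(w)h+w\gamma'(w)|Dw|.$$
Sums of products $\psi(x)\gamma(s)$ are dense in $C^1$ on compact sets. So every $C^1$ function $\Psi(x,s)$ with compact support in $x$ satisfies
$$\int h\,\Psi(x,w)\,dx+\int Y\cdot\nabla_x\Psi(x,w)\,dx+\int w\,\partial_s\Psi(x,w)\,|Dw|=0. \tag{13}$$

Adding a constant to $u$, we normalize $\|w\|_{L^\infty(B_{2R})}=1$. For $r\ge3$ put $\phi_r(t)=\min(|t|^r,|t|)$ and
$$\mathcal E(\lambda)=\int_{B_{2R}}\phi_r(h/\lambda)\,dx+(\lambda R)^{-r/2}R^N.$$

**Proposition 6.** *For every $\lambda>0$ there is $w_\lambda\in W^{1,r}(B_R)$, with $0\le w_\lambda\le2$, such that*
$$\lambda^{-r}\int_{B_R}|\nabla w_\lambda|^r+|B_R\cap\{w_\lambda\ne w\}|\le C(N,r)\,\mathcal E(\lambda).$$

*Proof.* Regard $B_{2R}$ as a subset of a torus $\mathbb T$. Choose $\Lambda\in C_c^\infty(B_{2R})$ with $0\le\Lambda\le\lambda$, $\Lambda=\lambda$ on $B_R$, and $|\nabla\Lambda|\le2\lambda/R$. Put $h^g=h1_{\{|h|\le\Lambda\}}$ and $h^b=h-h^g$, both extended by zero outside $B_{2R}$.

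Let $\beta$ be smooth, odd and nondecreasing, with $\beta=1$ on $[1,\infty)$. For $n\ge2$ put $\beta_n(t)=\beta(n\log t)$, with $\beta_n=-1$ for $t\le0$. Choose $h_n,w_n\in C^\infty(\mathbb T)$ such that
$$|h_n|\le\Lambda,\quad h_n\to h^g\text{ a.e.},\quad 0<w_n\le1,\quad\|\log w_n-\log w\|_{L^1(B_{2R})}\le n^{-2}.$$

Lemma 5, with $\varepsilon=n^{-2}$, gives a smooth function $\tilde w=\tilde w_n=e^y\le2$ with
$$\operatorname{div}(\tilde w\tilde z)=\tilde h:=h_n-(\Lambda+1/n)\beta_n(w_n/\tilde w).$$
Put $t=w/\tilde w$ and $p_n=\Lambda\beta_n(t)$. By the choice of $h_n$ and $w_n$, we have $\tilde h-(h^g-p_n)\to0$ in $L^r(\mathbb T)$.

We compare the two equations using two different test functions, as in the uniqueness proof of [MS]. Put $\tilde\gamma=|\beta_n|^{r-2}\beta_n$, and define $\gamma$ by $\gamma(1)=0$ and $t\gamma'(t)=\tilde\gamma'(t)$. The function $\tilde\gamma'$ is supported in $[e^{-1/n},e^{1/n}]$. Hence $|\gamma-\tilde\gamma|\le C/n$ and $0\le\tilde\gamma'\le Cn$.

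Let $\psi=\Lambda^{r-1}$. Use $\Psi(x,s)=\psi\gamma(s/\tilde w)$ in (13), and test the equation for $\tilde w$ with the $BV$ function $\psi\tilde\gamma(t)$. This gives
$$\int\psi\gamma(t)h+\int\gamma(t)Y\cdot\nabla\psi+\int\psi\tilde\gamma'(t)\big(|Dw|-Y\cdot\nabla y\,dx\big)=0,$$
$$\int\psi\tilde\gamma(t)\tilde h+\int\tilde\gamma(t)\tilde w\tilde z\cdot\nabla\psi+\int\psi\tilde\gamma'(t)\big(\tilde z\cdot Dw-w\tilde z\cdot\nabla y\,dx\big)=0.$$

We have $|Dw|\ge\tilde z\cdot Dw$. Also $(w\tilde z-Y)\cdot\nabla y\ge-\varepsilon$, because $|Y|\le w\le1$ and $\tilde z\cdot\nabla y\ge|\nabla y|-\varepsilon$. Subtracting the two identities therefore gives, as $n\to\infty$,
$$\int\psi\tilde\gamma(t)(h-\tilde h)\le3\int|\tilde\gamma(t)||\nabla\psi|+o(1).$$
Since $\psi\tilde\gamma(t)=|p_n|^{r-2}p_n$, it follows that
$$\int|p_n|^r\le\int\Lambda^{r-1}|h^b|+\frac{C\lambda}R\int_{B_{2R}}|p_n|^{r-2}+o(1).$$

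Both $\Lambda^{r-1}|h^b|$ and $|h^g|^r$ are at most $\lambda^r\phi_r(h/\lambda)$. Young's inequality gives
$$\limsup_{n\to\infty}\int_{\mathbb T}\big(|p_n|^r+|\tilde h|^r\big)\le C\lambda^r\mathcal E(\lambda).$$
By Proposition 4, the same bound holds for $\limsup\int|\nabla\tilde w_n|^r$.

A subsequence of $\tilde w_n$ thus converges, weakly in $W^{1,r}$ and a.e., to a function $w_\lambda$. At a.e. point of $B_R\cap\{w_\lambda\ne w\}$ we have $|p_n|=\lambda$ for all large $n$. Fatou's lemma completes the proof. ∎

**Proof of (a).** Let $\nabla w$ be the density of the absolutely continuous part of $Dw$, and let $Z_\lambda=B_R\cap\{w_\lambda\ne w\}$. By locality of the approximate differential [AFP, Proposition 3.73 and Theorem 3.83], $\nabla w_\lambda=\nabla w$ a.e. in $B_R\setminus Z_\lambda$.

By dominated convergence, $\lambda\mathcal E(\lambda)\to0$ as $\lambda\to\infty$. Hence $|Z_\lambda|\to0$ and
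$$\int_{Z_\lambda}|\nabla w_\lambda|\le\lambda|Z_\lambda|+\lambda^{1-r}\int_{B_R}|\nabla w_\lambda|^r\to0 .$$
So $w_\lambda\to w$ and $\nabla w_\lambda\to\nabla w$ in $L^1(B_R)$. This shows that $w\in W^{1,1}(B_R)$. Since $Dw=-e^{-u}Du$ and $u$ is finite $|Du|$-a.e., $Du$ is absolutely continuous. ∎

**Proof of (b).** Proposition 6 and Chebyshev's inequality give
$$|B_R\cap\{|\nabla w|>\lambda\}|\le C\int_{B_{2R}}\phi_r(h/\lambda)+C(\lambda R)^{-r/2}R^N. \tag{14}$$
Take $r>\max(3,2q)$ and integrate against $\lambda^{q-1}d\lambda$ over $\lambda>1/R$. The range $\lambda\le1/R$ contributes at most $CR^{N-q}$. ∎

## 5. Proof of Theorem 1(c)

To remove the weight $e^{-u}$, we need a Harnack inequality at the points where $f$ does not concentrate. Suprema and infima below are essential ones.

**Lemma 7.** *Let $1\le s\le N$ and $s>(N-1)/2$. There are $\kappa,L>0$, depending only on $N$ and $s$, with the following property. Let $u$ solve (1) near $\overline B_8$, with $\|f\|_{L^s(B_8)}\le\kappa$ and $\|f_-\|_{L^N(B_8)}\le\kappa$. Then*
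$$u(y)\le\inf_{B_2}u+L$$
*for a.e. $y\in B_1$ such that $\int_{B_t(y)}|f|\le\kappa t^{N-1}$ for all $t\le1$.*

*Proof.* The equation gives
$$|Du|(B_t(y))\le Ct^{N-1}+\int_{B_{2t}(y)}|f|. \tag{15}$$
Normalize $\int_{B_4}u=0$. Poincaré's inequality then gives $\|u\|_{L^1(B_4)}\le C$. Below, $\zeta\ge0$ is a cutoff function and $N'=N/(N-1)$.

*Upper bound.* In (13) take $\Psi=\zeta\gamma_j$, where the $\gamma_j$ are smooth nonincreasing approximations of $1_{(-\infty,e^{-k})}$ from below. With $A=\{u>k\}$, lower semicontinuity gives
$$\int\zeta|D1_A|\le\int_A(\zeta|f|+|\nabla\zeta|).$$

Suppose that $|A\cap B_t(y)|\le\kappa_0t^N$ and $\int_{B_t(y)}|f|\le\kappa_0t^{N-1}$. If $\kappa_0=\kappa_0(N)<|B_1|$ is small, Sobolev's inequality gives
$$|A\cap B_{t/2}(y)|\le C\kappa_0^{N'}t^N\le\kappa_0(t/2)^N.$$
Take $\kappa\le\kappa_0$, and choose $k=k(N)$ so large that $|A\cap B_2|\le\kappa_0$. By induction, no point $y$ as in the statement is a density point of $A$. So $u(y)\le k$ for a.e. such $y$.

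*A mean value inequality.* Taking $\Psi(x,w)=\zeta w^{\alpha-1}$ in (13), with $\alpha\ge2$, gives
$$\int\zeta|Dw^\alpha|\le2\int w^\alpha(\zeta f_-+|\nabla\zeta|).$$
For small $\kappa$, Sobolev's inequality absorbs the term with $f_-$. So $\|\zeta w^\alpha\|_{N'}\le C\int w^\alpha|\nabla\zeta|$, with $C$ independent of $\alpha$. Moser's iteration yields, for every ball $B\subset B_8$,
$$\sup_{B/2}w^2\le C|B|^{-1}\int_Bw^2. \tag{16}$$

*Lower bound.* Fix $\vartheta>0$ with $(1+\vartheta)(N-1-s)<s$. Let $E_k$ be the support of the measure $1_{\{u<-k\}}dx$. For $y_k\in E_k\cap B_3$, put $d_k=\min(1,\operatorname{dist}(y_k,E_{k+1}))$.

We claim that if $k\ge k_0(N,s)$, there is $t_k>d_k$ with
$$t_k\le2k^{-1-\vartheta}+C\int_{B_{t_k}(y_k)}|f|^s. \tag{17}$$

If $d_k\le k^{-1-\vartheta}$, take $t_k=2k^{-1-\vartheta}$. Otherwise let $B=B_{d_k}(y_k)$. Then $w\le e^{k+1}$ on $B$, while $\sup_{B/2}w\ge e^k$. By (16), $u\le-k+C$ on a fixed fraction of $B$.

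Apply Poincaré's inequality on the balls $B_t(y_k)$ with $t=2^jd_k\le1$, $j\ge0$, and telescope the mean values. The mean over the largest of these balls is bounded, so
$$k\le C+C\sum_tt^{1-N}|Du|(B_t(y_k)).$$
There are at most $C\log k$ terms. By (15), for large $k$ there is $t_k\in[2d_k,2]$ with
$$t_k^{1-N}\int_{B_{t_k}(y_k)}|f|\ge ck/\log k.$$
Hölder's inequality, the bound $t_k\ge k^{-1-\vartheta}$ and the choice of $\vartheta$ now give
$$\int_{B_{t_k}(y_k)}|f|^s\ge c(k/\log k)^st_k^{N-s}\ge ct_k.$$
This proves (17).

For $k_0$ large and $\kappa$ small, (17) forces $d_k<t_k<1$. So there is $y_{k+1}\in E_{k+1}$ with $|y_{k+1}-y_k|<t_k$.

Suppose that $E_{k_0}$ meets $B_2$, and start such a chain there. It leaves $B_3$ after finitely many steps, because $u$ is bounded below. The union of the balls $B_{t_k}(y_k)$ is then a connected set joining $B_2$ to the complement of $B_3$.

Choose a disjoint subfamily of these balls whose triples cover this union. Summing (17) over the subfamily gives
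$$1\le6\sum t_k\le12\sum_{k\ge k_0}k^{-1-\vartheta}+C\kappa^s.$$
This is false for $k_0$ large and $\kappa$ small. Hence $u\ge-k_0$ in $B_2$. ∎

**Proof of (c).** If $q>N$, take $s=N$. Otherwise take $s\in[1,N]$ with $(N-1)/2<s<q$. Let $\kappa,L$ be given by Lemma 7, and put $r=2N(q+1)$. Set $f=0$ outside $B_{2R}$ and define
$$m(x)=\sup_{t>0}t^{-N/s}\|f\|_{L^s(B_t(x))}.$$
We claim that for $\lambda\ge8/R$,
$$|B_R\cap\{|\nabla u|>\lambda\}|\le C\int\phi_r(f/\lambda)+C\int\min(m/\lambda,1)^{q+1}+C(\lambda R)^{-r/2}R^N. \tag{18}$$
The maximal theorem gives $\|m\|_q\le C\|f\|_q$. So (c) follows by integrating (18) against $\lambda^{q-1}d\lambda$.

The function $u(\cdot/\lambda)$ solves (1) with datum $\lambda^{-1}f(\cdot/\lambda)$. To prove (18), we may therefore assume $\lambda=1$ and $R\ge8$.

Fix a small $\kappa_1\le\kappa$. For $x\in B_R$, let $\varrho(x)$ be the largest $t\le R/8$ with $\|f\|_{L^s(B_{8t}(x))}\le\kappa_1$. This function is $\frac18$-Lipschitz. It is at least $1$ on
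$$G=\{x\in B_R:\ m(x)\le8^{-N}\kappa_1\}.$$
The measure of $B_R\setminus G$ is bounded by the second term in (18).

By Vitali's lemma, cover $G$ by balls $B^i=B_{t_i}(x_i)$, with $x_i\in G$ and $t_i=\varrho(x_i)$, such that the balls $B^i/5$ are disjoint. Since $\varrho$ is $\frac18$-Lipschitz, the balls $2B^i$ have bounded overlap.

Since $t_i\ge1$ and $s\le N$, we have $t_i^{1-N/s}\|f\|_{L^s(8B^i)}\le\kappa_1$. Also $\|f_-\|_{L^N(8B^i)}\le\kappa$ in both cases of (c). For $y\in G\cap B^i$ and $t\le t_i$,
$$t^{1-N}\int_{B_t(y)}|f|\le Ct^{1-N/s}\|f\|_{L^s(B_t(y))}\le C\kappa_1\le\kappa.$$
Here we used $y\in G$ when $t\le1$, and $B_t(y)\subset8B^i$ when $t\ge1$.

Lemma 7, rescaled, now gives $w\ge e^{-L}\sup_{2B^i}w$ a.e. on $G\cap B^i$. Normalize $\sup_{2B^i}w=1$ and apply (14) on $B^i$ at height $e^{-L}$. We obtain
$$|G\cap B^i\cap\{|\nabla u|>1\}|\le C\int_{2B^i}\phi_r(f)+Ct_i^{-r/2}|B^i|.$$

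The last terms with $t_i=R/8$ sum to at most $CR^{N-r/2}$. If $t_i<R/8$, then $m\ge\kappa_1(10t_i)^{-N/s}\ge ct_i^{-N}$ on $B^i$. In that case $t_i^{-r/2}\le C\min(m,1)^{q+1}$ on $B^i$. Summing over $i$ proves (18). ∎

## 6. The Dirichlet problem and two examples

**Proof of Corollary 2.** The solution lies in $BV(\Omega)$ and has zero trace. Theorem 1(a) therefore gives $u\in W_0^{1,1}(\Omega)$.

If $\Omega$ is convex or $C^{1,1}$, there is $K\ge0$ such that
$$\int_{\partial\Omega}|\psi|\,d\mathcal H^{N-1}\le\int_{\mathbb R^N\setminus\Omega}(|\nabla\psi|+K|\psi|)\qquad(\psi\in C_c^\infty(\mathbb R^N)).$$
For $C^{1,1}$ domains, apply the divergence theorem to a Lipschitz extension of the normal with length at most one. For convex domains one may take $K=0$. Indeed, $\operatorname{dist}(\cdot,\Omega)$ is convex, and its distributional Laplacian dominates $\mathcal H^{N-1}|_{\partial\Omega}$.

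The normal trace $[z,n]$ on $\partial\Omega$ is bounded by one [An]. By the Hahn–Banach theorem there are $z_e,f_e$ on $\mathbb R^N\setminus\Omega$, with $|z_e|\le1$ and $|f_e|\le K$, such that
$$-\int_{\partial\Omega}[z,n]\psi\,d\mathcal H^{N-1}=\int_{\mathbb R^N\setminus\Omega}(z_e\cdot\nabla\psi-f_e\psi).$$
Extend $(u,z,f)$ by $(0,z_e,f_e)$. By Green's formula, this is a solution of (1) in $\mathbb R^N$.

The Sobolev regularity follows from Theorem 1 applied on small balls, on which $\|f_e\|_{L^N}\le\kappa$. If $\Omega$ is convex, then $f_e=0$. In that case let $R\to\infty$ in (14) and (18), with $r=2N(q+1)$, and integrate in $\lambda$. ∎

**Failure at $q=\infty$.** Near the origin of $\mathbb R^2$, put
$$\rho=(x_1^4+x_2^2)^{1/4},\qquad M=\log\log\frac1\rho,\qquad u=Mx_2+\tfrac12M(M-1)x_1^2.$$
With $\delta=M/\log(1/\rho)$, differentiation gives
$$u_1=O(M^2\rho),\qquad u_2=M+O(\delta),$$
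$$u_{11}=M(M-1)+O(\delta),\qquad u_{12}=O(\delta/\rho),\qquad u_{22}=O(\delta/\rho^2).$$
Hence $|\nabla u|=M+o(1)$ and
$$\operatorname{div}\frac{\nabla u}{|\nabla u|}=\frac{u_{11}u_2^2-2u_1u_2u_{12}+u_{22}u_1^2}{|\nabla u|^3}=M-1+o(1).$$
The origin is removable because $\nabla u/|\nabla u|$ is bounded. So $u$ solves (1) near the origin with a continuous positive $f$, but $u$ is not Lipschitz. Adding dummy variables gives an example in every dimension.

**Failure of (c) for signed data at $q=N$.** Take
$$u=(N-1)\log\max(|x|,\varepsilon),\qquad z=x/\max(|x|,\varepsilon).$$
Then $f=-N\varepsilon^{-1}1_{B_\varepsilon}$ has $L^N$ norm independent of $\varepsilon$, while $\|\nabla u\|_{L^N(B_1)}\to\infty$ as $\varepsilon\to0$.
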